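\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz-cd}
\usepackage[margin=3cm]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\Err}{\mathcal E}
\newcommand{\Good}{\mathcal G}
\newcommand{\F}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\At}{\widetilde A}
\newcommand{\Kt}{\widetilde K}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{A mean field limit for a strongly magnetized\\ Coulomb plasma in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
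\maketitle

\begin{abstract}
\noindent
Existing derivations of kinetic equations from three-dimensional point charges cut off the Coulomb force, add noise, or assume a cold gas. We give a derivation that does none of these, for a plasma in a uniform magnetic field of strength $B\geq N^{1+\varepsilon}$. In this regime the cyclotron radius is smaller than the distance of closest approach. We prove propagation of chaos in total variation towards the Vlasov--Poisson equation for the motion along the field lines, on every bounded time interval and with a polynomial rate. We also show that the fluctuations are Gaussian. We bound the ratio of the $N$ particle density to a product state, and we estimate error terms by counting excitations as in Neiss and Pickl \cite{NP}. The Coulomb force creates pairs of excitations with an amplitude that is not square integrable. We remove this term by a pair correlation built from the exact two-body motion.
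\end{abstract}

\section{Introduction}

The Vlasov--Poisson equation is the basic model of a collisionless plasma. It is expected to follow from Newton's equations for $N$ point charges as $N\to\infty$. The corresponding statement is classical for Lipschitz forces \cite{BH,Dob}. It has been extended to mildly singular forces \cite{HJ}, to bounded forces \cite{JW} and to square integrable forces \cite{BDJ}. Recently Duerinckx and Jabin \cite{DJ} reached the planar Coulomb force. In three dimensions their theorem covers forces of size $|x|^{-a}$ up to $a\approx1.67$. They point out that the Coulomb force, $a=2$, is beyond their method because it is not in $H^{-1/2}_{\rm loc}$. The results that do reach $a=2$ require a cutoff \cite{LP}, at best of radius close to $N^{-5/12}$ \cite{FHP}, or noise \cite{FW}, or monokinetic data \cite{Ser}. All $a<2$ are treated in \cite{NN}, with a vanishing noise.

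Many plasmas are confined by a magnetic field. When the field is strong, each charge is tied to a field line, and the Vlasov--Poisson equation reduces to an equation for the motion along the lines \cite{FS,GSR}. This reduced equation has three space variables and one velocity variable, and its force is generated by the full three-dimensional Coulomb potential. Joint mean field and strong field limits are known for monokinetic data in the plane \cite{HKI}. To our knowledge, the reduced kinetic equation has not been derived from point charges. \\

\noindent In this paper we derive it from the exact deterministic dynamics, for fields $B\geq N^{1+\varepsilon}$. In the mean field scaling the cyclotron radius is $1/B$, and two charges with thermal velocities approach each other down to the distance $1/N$. Our condition is therefore, up to the factor $N^\varepsilon$, the definition of a \emph{strongly magnetized} plasma \cite{ON}. This regime is realized in experiments with cold electrons \cite{BFM}. The parallel velocities may be far from equilibrium, while the perpendicular velocities are assumed to be independent of the other variables at time zero. The force along the lines is $x_3/(4\pi|x|^3)$, which is still not in $H^{-1/2}_{\rm loc}$. \\

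\noindent We estimate error terms in the $L^2$ setting of Neiss and Pickl \cite{NP}. The square root of the $N$ particle density is a symmetric $L^2$ function, and it can be compared with a condensate by the projections and the counting operator of \cite{P1}. In this picture the leading error is the creation of two excitations, and its amplitude is square integrable only if the force is. For singular quantum systems one removes such a term by building the two-body scattering solution into the ansatz \cite{P2}. We do the same here.

For an unmagnetized gas the resulting pair correlation would extend along the whole outgoing trajectory and would not be square integrable. Two charges on neighbouring field lines, however, either pass each other or exchange their velocities, so that nothing is left after the encounter. This is well known in plasma physics \cite{EF,ON}. We show that it leads to an explicit pair correlation which is as singular as the potential, $1/|x|$, and hence lies in $L^2$. For Maxwellian velocities it reduces to the Gibbs factor used in \cite{BJW,FW}. Unlike \cite{NP}, we cannot use derivatives of the $N$ particle wave function. We close the estimates with a stopping time and a pathwise form of the entropy inequality used in \cite{JW}. \\

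\noindent Section \ref{sec:eq} introduces the equations and explains how they are related. Section \ref{sec:wp} shows that they have global solutions. Section \ref{sec:mf} proves the mean field limit, Theorem \ref{thm:main}. The problem without a magnetic field remains open; see Remark \ref{rmk:scope}.

\section{Hierarchy of equations}\label{sec:eq}

Positions lie in $\T^3=\R^3/\mathbb Z^3$, and $|x|$ is the distance to the origin. The interaction is the periodic Coulomb potential $V$, defined by $-\Delta V=\delta_0-1$ and $\int V=0$. It is even, it is smooth away from $0$, and $V-1/(4\pi|x|)$ is smooth near $0$. We set
\[
e=(0,0,1),\qquad K=-\partial_3V,\qquad Jv=v\times e,\qquad n=N-1,
\]
and split velocities as $v=ue+v^\perp$. Note that $J^2v=-v^\perp$.

\subsection{Overview of dynamical systems}

\subsubsection{Magnetized Coulomb system}

The particles obey the Newton--Lorentz equations
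\begin{equation}\label{NL}\tag{NL\textsuperscript{N}}
\dot x_i=v_i,\qquad \dot v_i=\F_i+BJv_i,\qquad \F_i=-\frac1n\sum_{k\neq i}\nabla V(x_i-x_k).
\end{equation}
Their joint density is $F_N(t)$. Initially they are independent, with
\begin{equation}\label{In}\tag{In}
F_N(0)=\big(f_0(x,u)\,m(v^\perp)\big)^{\otimes N},\qquad f_0=e^{-u^2/2+b_0(x,u)},\qquad m=e^{-\chi(|v^\perp|^2/2)}.
\end{equation}
Here $f_0$ and $m$ are probability densities. The function $b_0$ is arbitrary in $C_b^\infty(\T^3\times\R)$, meaning that it is bounded together with all its derivatives. We assume that $\chi\in C^2$, that $\chi'$ and $\chi''$ are bounded, and that $\chi(s)\geq cs-C$ for some $c,C>0$. Probability and expectation with respect to \eqref{In} are denoted by $\PP$ and $\E$.

\subsubsection{Guiding centre system}

The guiding centres $X_i=x_i+B^{-1}Jv_i$ satisfy the exact equations
\begin{equation}\label{GC}\tag{GC\textsuperscript{N}}
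\dot X_i=u_ie+B^{-1}J\F_i,\qquad \dot u_i=e\cdot\F_i .
\end{equation}
The map $(x,v)\mapsto(X,v)$ preserves Lebesgue measure. We write $z_i=(X_i,u_i)$. For $B=\infty$ the variables $z_i$ form a closed system, and the derivative along its flow is
\[
\D=\partial_t+\sum_i\Big(u_i\,e\cdot\nabla_{X_i}+\frac1n\sum_{k\neq i}K(X_i-X_k)\,\partial_{u_i}\Big).
\]

\subsubsection{Parallel Vlasov--Poisson system}

The mean field equation for $f(t,x,u)$ is
\begin{equation}\label{VP}\tag{VP$_\parallel$}
Df:=\partial_tf+u\,\partial_3f+E\,\partial_uf=0,\qquad E=K*\rho,\qquad \rho=\int_\R f\,\dd u .
\end{equation}
We write $\ell=\log f$ and $\psi=\partial_u\ell$. Then $D\ell=0$ and $\int\psi f\,\dd u=0$.

\subsubsection{Pseudo wave functions}

As in \cite{NP}, we pass to the normalized $L^2$ functions
\[
\alpha_N(t)=\sqrt{F_N(t)},\qquad \alpha(t,x,v)=\sqrt{f(t,X,u)\,m(v^\perp)} .
\]
We call $\alpha^{\otimes N}$ the condensate. Probability and expectation with respect to $(\alpha(t)^2)^{\otimes N}$ are denoted by $\PP_t$ and $\E_t$. Define the function $A$ by $\alpha_N=e^{A/2}\alpha^{\otimes N}$. A subscript $t$ on a function of the configuration means that it is evaluated along the solution of \eqref{NL} at time $t$. For every function $\Phi\geq0$ we then have
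\begin{equation}\label{eq:change}
\E\big[e^{-A_t}\Phi_t\big]=\E_t\Phi .
\end{equation}

\subsection{Relation of ensembles}

\begin{figure}[ht]
\centering
\begin{tikzcd}[column sep=huge,row sep=large]
\text{Parallel Vlasov--Poisson: } f & \text{Newton--Lorentz: } F_N \arrow[l,dashed,"\text{Thm. \ref{thm:main}}"'] \\
\text{Condensate: } \alpha^{\otimes N} \arrow[u,"\alpha^2=fm"] \arrow[r,dashed,"e^{A/2}"] & \text{Pseudo wave function: } \alpha_N \arrow[u,"F_N=\alpha_N^2"']
\end{tikzcd}
\caption{\label{fig}The mean field limit in the upper row follows from a bound on $A$ in the lower row.}
\end{figure}

\noindent Figure \ref{fig} shows the plan. By \eqref{eq:change}, as long as $A$ is at most a small multiple of $\log N$, an error that is polynomially small in the condensate is also small for the true dynamics. The time derivative of $A$ is not small in this sense, since it contains the Coulomb force. We therefore subtract from $A$ a pair correlation $G$ and a cyclotron correction $P$. The derivative of $A-G-P$ consists of a bounded term, a pair term with a square integrable kernel, and polynomially small errors. The counting operator shows that the pair term and $G$ have exponential upper tails. A Gronwall argument then keeps $A$ below its threshold.

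\section{Global well-posedness}\label{sec:wp}

\begin{thm}[The $N$ particle system]
For initial positions that are pairwise distinct, \eqref{NL} has a unique global solution. The flow preserves Lebesgue measure, and $F_N$ is constant along it.
\end{thm}

\begin{proof}
The energy $\frac12\sum_i|v_i|^2+\frac1n\sum_{i<k}V(x_i-x_k)$ is conserved. Since $V$ is bounded below and tends to $+\infty$ at the origin, the velocities stay bounded and the particles stay apart. The vector field is divergence free.
\end{proof}

\begin{thm}[The mean field system]\label{thm:vp}
Equation \eqref{VP} has a unique global smooth solution with initial value $f_0$. It has the form $f=e^{-u^2/2+b}$, where $b(t)$ and $E(t)$ are bounded in $C_b^\infty$ on bounded time intervals.
\end{thm}

\begin{proof}
The usual iteration along characteristics gives a unique local solution, so it suffices to prove a priori bounds on $[0,T]$. Let $Z(t)$ be the characteristic flow from time $t$ back to time $0$, and let $I(t)=\int_0^t\|E\|_\infty$. Then $f\leq C\exp(-(|u|-I)_+^2/2)$, and so $\|\rho\|_\infty\leq C(1+I)$. Since $K\in L^1$, we get $I'\leq C(1+I)$. Hence $I$, $\rho$ and $E$ are bounded. In particular $|(\nabla^jf_0)\circ Z|\leq C_je^{-u^2/4}$ for all $j$.

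Next,
\[
\|\nabla\rho\|_\infty\leq C\|\nabla Z\|_\infty\leq C\exp\int_0^t\big(1+\|\nabla E\|_\infty\big).
\]
For bounded $\rho$, the standard estimate for the Coulomb field gives $\|\nabla E\|_\infty\leq C\log(2+\|\nabla\rho\|_\infty)$. Gronwall's lemma now bounds $\nabla E$. Let $j\geq2$ and suppose that the derivatives of lower order are bounded. Then
\[
\|\nabla^jE\|_\infty\leq C\|\nabla^j\rho\|_\infty\leq C\big(1+\|\nabla^jZ\|_\infty\big)\leq C\Big(1+\int_0^t\|\nabla^jE\|_\infty\Big).
\]
So all derivatives of $E$ and $Z$ are bounded.

Finally $Db=uE$, and therefore $D(b+V*\rho)=\partial_t(V*\rho)=K*\int uf\,\dd u$. The right-hand side is bounded in $C_b^\infty$. Integration along characteristics gives the claim for $b$.
\end{proof}

\section{Mean field limit}\label{sec:mf}

We fix $T>0$ and $\varepsilon>0$, and we assume $B\geq N^{1+\varepsilon}$. Without loss of generality $\varepsilon\leq2/5$. We use the parameters
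\begin{equation}\label{eq:par}
\eta=\frac\varepsilon4\leq\frac1{10},\qquad r=N^{-3/4},\qquad r_0=N^{-1-\eta},\qquad M=\frac\eta4\log N .
\end{equation}
Constants, including those implied by $\lesssim$, do not depend on $N$, $B$ or $t\in[0,T]$. We always assume that $N$ is large. The main result, Theorem \ref{thm:main}, is stated at the end of the section.

\begin{defn}[Projections and counting operator {\cite{P1,NP}}]
Let $p_j$ be the projection onto $\alpha(t)$ in the $j$-th variable. Let $q_j=1-p_j$ and $\mathcal N=\sum_jq_j$. We identify a function $\Phi$ with the vector $\Phi\,\alpha^{\otimes N}$. Then the condensate is the function $1$, and $p_j$ is the average over particle $j$.

For a kernel $h(z,z')$, we denote by $p$ and $p'$ the averages over $z$ and $z'$ with respect to $f(t)$. We set $q=1-p$ and $q'=1-p'$. Norms of kernels are taken in $L^2(f\otimes f)$, or in $L^2(f)$ if one variable is fixed, unless stated otherwise. For real symmetric $h$ we define
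\[
\U[h]=\frac1n\sum_{i<k}(qq'h)(z_i,z_k).
\]
\end{defn}

\begin{rmk}
The vector $\U[h]$ has exactly two excitations. In probabilistic terms it is a degenerate U-statistic. Part (ii) of the next lemma could also be obtained from \cite{GLZ}, but the counting operator gives a short direct proof.
\end{rmk}

\begin{lem}[Counting estimate]\label{lem:count}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item We have $\E_t\,\U[h]^2\leq\|h\|^2$ and $\E_t|\U[h]|\leq2N\|h\|_{L^1(f\otimes f)}$.
\item There is an absolute constant $c_0>0$ with the following property. Let $\sigma>0$ and $N\geq N_0(\sigma)$. Assume that
\begin{equation}\label{eq:adm}
\|h\|\leq\sigma,\qquad\sup_z\|h(z,\cdot)\|\leq N^{1/4},\qquad\sup|h|\leq N^{4/5}.
\end{equation}
Then $\PP_t(|\U[h]|>\lambda)\leq8e^{-c_0\lambda/\sigma}$ for $0\leq\lambda\leq\log^2N$.
\end{enumerate}
\end{lem}

\begin{proof}
The summands of $\U[h]$ are orthogonal, which gives the first bound in (i). The second is the triangle inequality.

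For (ii), regard $\hat h=(qq'h)(z_i,z_k)$ as a multiplication operator and insert $1=(p_i+q_i)(p_k+q_k)$ on both sides. Since $p_i\hat hp_i=p_k\hat hp_k=0$, a block survives only if each of the two indices carries at least one $q$. Let $\nu\in\{2,3,4\}$ be the total number of $q$'s in the block. For $\nu=2$ we use $\|\hat hp_ip_k\|_{\rm op}\leq\sigma$ and $\|p_k\hat hp_i\|_{\rm op}\leq\sigma$. For $\nu=3$ we use $\|\hat hp_k\|_{\rm op}\leq4N^{1/4}$. For $\nu=4$ we use $\|\hat h\|_{\rm op}\leq4N^{4/5}$.

Let $\Pi_{ik}$ be one of the four products of projections, and let it contain $a$ factors $q$. If $\Phi$ has at most $l$ excitations, then $\sum_{i\neq k}\|\Pi_{ik}\Phi\|^2\leq l^aN^{2-a}\|\Phi\|^2$. Moreover, multiplication by $\U[h]$ raises $\mathcal N$ by at most two. Suppose that $\Phi$ has at most $l-2$ excitations, with $l\leq2\log^3N$. Testing $\U[h]\Phi$ against vectors with at most $l$ excitations and using Cauchy--Schwarz in $(i,k)$, we find
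\[
\|\U[h]\Phi\|\leq C\big(\sigma l+N^{-1/4}l^{3/2}+N^{-1/5}l^2\big)\|\Phi\|\leq C'\sigma l\,\|\Phi\|,
\]
where $C$ and $C'$ are absolute constants. Starting from the condensate and iterating gives
\[
\E_t\,\U[h]^{2j}\leq(2C'\sigma j)^{2j}\qquad\text{for }j\leq\log^3N.
\]
Now apply Markov's inequality with $j=\lfloor\lambda/(2\mathrm eC'\sigma)\rfloor$, where $\mathrm e=\exp(1)$.
\end{proof}

\noindent We now construct the pair correlation. For two points $z=(X,u)$ and $z'=(X',u')$, we write $Y=X-X'$, $w=u-u'$ and $\bar u=(u+u')/2$. When $|Y|<1/8$, we denote by $\bar x$ the midpoint of $X$ and $X'$.

\begin{defn}[Pair correlation]
Let $\theta$ be smooth, with $0\leq\theta\leq1$, $\theta=1$ on $[0,1/2]$ and $\theta=0$ on $[1,\infty)$. For $\delta\in(0,1/8)$, to be fixed in Lemma \ref{lem:tails}, let
\[
W(Y)=\frac{\theta(|Y|/\delta)}{4\pi|Y|},\qquad K_W=-\partial_3W .
\]
For $a\geq0$ define
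\[
\beta(t,\bar x,\bar u,a)=\int_{-1/2}^{1/2}\partial_u\psi(t,\bar x,\bar u+s\sqrt a)\,\dd s
=\frac{\psi(t,\bar x,\bar u+\frac12\sqrt a)-\psi(t,\bar x,\bar u-\frac12\sqrt a)}{\sqrt a}.
\]
We set
\[
g(t,z,z')=\int_0^{W(Y)}\beta\Big(t,\bar x,\bar u,w^2+\frac{4s}n\Big)\dd s,\qquad G=\U[g],\qquad\Theta=\sum_i\ell(t,z_i)+G .
\]
\end{defn}

\begin{rmk}
The kernel $g$ is symmetric. Let $L(a)=\ell(t,\bar x,\bar u+\frac12\sqrt a)+\ell(t,\bar x,\bar u-\frac12\sqrt a)$. Then $L'=\beta/4$, and so
\begin{equation}\label{eq:L}
g/n=L(w^2+4W/n)-L(w^2).
\end{equation}
The quantity $w^2+4W/n$ is conserved when two particles on fixed field lines interact through $W/n$. Adding $g/n$ thus replaces their actual velocities by their asymptotic ones. Whether the particles pass or reflect makes no difference, because $L$ is symmetric in the two velocities.
\end{rmk}

\noindent Let $D_2=\partial_t+u\,\partial_{X_3}+u'\partial_{X'_3}+E(X)\partial_u+E(X')\partial_{u'}$, and let
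\[
g_*=n^{-1}K_W(Y)\,(\partial_u-\partial_{u'})g .
\]

\begin{lem}[Two-body identity]\label{lem:two}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item We have $|g|\leq C_0W$ and $g\leq C_0n$, where $C_0$ does not depend on $\delta$. Moreover,
\[
|\partial_ug|+|\nabla_{\bar x}g|+|(\partial_t+\bar u\,\partial_{\bar x_3})g|\lesssim|Y|^{-1},\qquad|\nabla_Xg|\lesssim|Y|^{-2}.
\]
\item The kernel $h_1=K(Y)(\psi(z)-\psi(z'))+D_2g+g_*$ satisfies $|h_1|\lesssim|Y|^{-1}+|w|$.
\item We have $|p'g_*|\lesssim1/N$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(i)} We have $\psi=-u+\partial_ub$. By Theorem \ref{thm:vp} and the first formula for $\beta$,
\begin{equation}\label{eq:beta}
|\beta|+|\nabla_{\bar x}\beta|+|\partial_{\bar u}\beta|+\sqrt a\,|\partial_a\beta|+\sqrt a\,|\partial_a\nabla_{\bar x}\beta|\lesssim1 .
\end{equation}
Differentiating $D\ell=0$ gives $(\partial_t+u\partial_3)\psi=H$, where $H=-\partial_3\ell-E\partial_u\psi$ has a bounded $u$ derivative. Let the subscripts $\pm$ denote evaluation at $\bar u\pm\frac12\sqrt a$. The second formula for $\beta$ shows that
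\[
(\partial_t+\bar u\,\partial_{\bar x_3})\beta=\frac{H_+-H_-}{\sqrt a}-\frac{(\partial_3\psi)_++(\partial_3\psi)_-}2,
\]
which is bounded. In the integral defining $g$ we have $|w|\leq\sqrt a$, so the bounds on $|g|$ and on its derivatives follow. Since $L(a)=-\bar u^2-a/4+b_++b_-$ and $W\geq0$, formula \eqref{eq:L} gives $g\leq4n\|b\|_\infty$.

\textbf{(ii)} In the variables $(\bar x,Y,\bar u,w)$ we have $\partial_u-\partial_{u'}=2\partial_w$ and
\[
D_2=(\partial_t+\bar u\,\partial_{\bar x_3})+w\,\partial_{Y_3}+E(X)\partial_u+E(X')\partial_{u'} .
\]
Displaying only the last argument of $\beta$, we compute
\begin{equation}\label{eq:gstar}
g_*=wK_W\big[\beta(w^2+4W/n)-\beta(w^2)\big],\qquad w\,\partial_{Y_3}g=-wK_W\,\beta(w^2+4W/n).
\end{equation}
Their sum is $-wK_W\beta(w^2)=-K_W\big(\psi(\bar x,u)-\psi(\bar x,u')\big)$. Therefore
\begin{align*}
h_1={}&(K-K_W)\big(\psi(z)-\psi(z')\big)\\
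&+K_W\big[\psi(X,u)-\psi(\bar x,u)-\psi(X',u')+\psi(\bar x,u')\big]\\
&+(\partial_t+\bar u\,\partial_{\bar x_3})g+E(X)\partial_ug+E(X')\partial_{u'}g .
\end{align*}
The function $K-K_W$ is bounded, so the first line is $O(1+|w|)$. The bracket in the second line is $O(|Y|)$. The third line is covered by (i) and the symmetry of $g$.

\textbf{(iii)} We have $p'g_*=\int g_*\,f(X-Y,u')\,\dd Y\dd u'$, where $\bar x=X-Y/2$ in \eqref{eq:gstar}. Replace both $\bar x$ and $X-Y$ by $X$. The integrand becomes odd in $Y$. It is integrable because $|g_*|\lesssim|w||Y|^{-2}$, so its integral vanishes. By \eqref{eq:beta}, the function $w[\beta(w^2+4W/n)-\beta(w^2)]$ and its $\bar x$ gradient are $O(W/n)$. Also $f+|\nabla_xf|\lesssim e^{-u'^2/2}$. The replacement therefore costs at most $Cn^{-1}\int|Y||K_W|W\,\dd Y\lesssim1/N$.
\end{proof}

\noindent In the next two lemmas we use the notation
\[
S_i^{(a)}=\frac1N\sum_{k\neq i}|X_i-X_k|^{-a},\qquad S=\frac1N\sum_iS_i^{(2)} .
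\]
Since the torus is bounded, $S_i^{(a)}\gtrsim1$.

\begin{lem}[The guiding centre derivative]\label{lem:gc}
There are a constant $\sigma_1$, a symmetric kernel $h(t)$ satisfying \eqref{eq:adm} with $\sigma=\sigma_1$, and a function $\Err_1\geq0$ such that
\[
|\D\Theta|\leq Q+C+\Err_1,\qquad Q=\min\{|\U[h]|,\log^2N\},\qquad\E_t\Err_1\lesssim N^{-1/8}.
\]
\end{lem}

\begin{proof}
Set
\[
\Kt(z,z')=q'K=K(Y)-E(X),\qquad\gamma=\partial_u(qq'g)=q'\partial_ug,
\]
and write $\Kt_{ik}=\Kt(z_i,z_k)$, and likewise for other kernels. The operator $\D$ is the mean field transport of all particles plus $n^{-1}\sum_{i\neq j}\Kt_{ij}\partial_{u_i}$. Since $f$ solves \eqref{VP} and $g$ is locally in $W^{1,1}$, we have $D_2\,qq'g=qq'D_2g$. Since $\int\psi f\,\dd u=0$, we have $\Kt\psi(z)=qq'[K\psi(z)]$. Together with $D\ell=0$ and the oddness of $K$, this gives
\begin{align}
\D\Theta={}&\U\big[K(\psi(z)-\psi(z'))+D_2g\big]\tag{I}\\
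&+n^{-2}\sum_{i\neq k}\Kt_{ik}\gamma_{ik}\tag{II}\\
&+n^{-2}\sum_{i,j,k\ \text{distinct}}\Kt_{ij}\gamma_{ik}.\tag{III}
\end{align}

\noindent\textbf{Term (II).} By Lemma \ref{lem:two}(i),
\[
\Kt\gamma=K_W\partial_ug+(K-K_W-E)\partial_ug-\Kt\,p'\partial_ug=K_W\partial_ug+O(|Y|^{-2}).
\]
Hence $\text{(II)}=n^{-1}\sum_{i<k}(g_*)_{ik}+O(S)$. By Lemma \ref{lem:two}(iii), the first sum equals $\U[g_*]+O(1)$. We conclude that
\[
\text{(I)}+\text{(II)}=\U[h_1]+O(1+S).
\]
The pairs with $|Y|\leq r$ contribute $O(r)$ to $\E_tS$. The remaining part of $S$ has bounded mean. Its kernel has squared norm $O(1/r)$, so its variance is $O(1/(Nr))=O(N^{-1/4})$. Thus $S$ is at most a constant plus a term of expectation $O(N^{-1/8})$. \\

\noindent\textbf{Term (III).} The kernel $\Kt_{ij}\gamma_{ik}$ is annihilated by $p_j$ and by $p_k$. We split it with $1=p_i+q_i$. The $p_i$ part is the kernel
\[
\kappa(z',z'')=\int\Kt(z,z')\,\gamma(z,z'')\,f(z)\,\dd z .
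\]
It is centred in both variables, and
\[
|\kappa|\lesssim\int|X-X'|^{-2}|X-X''|^{-1}\,\dd X\lesssim|X'-X''|^{-1}.
\]
It contributes $\U[h_2]$, where $h_2(z,z')=\frac{N-2}n\big(\kappa(z,z')+\kappa(z',z)\big)$.

In the $q_i$ part we write $K=K^>+K^<$, according to whether $|Y|>r$ or $|Y|\leq r$, and we set $\Kt^{\gtrless}=q'K^{\gtrless}$. We have
\[
\sup_z\|\Kt^>(z,\cdot)\|^2\lesssim r^{-1},\qquad\sup_z\|\gamma(z,\cdot)\|\lesssim1,
\]
and the average of $|\Kt^<|$ over either variable is $O(r)$.

The function $q_i[\Kt^>_{ij}\gamma_{ik}]$ has its three excitations exactly at $i$, $j$ and $k$. Terms with different index sets are therefore orthogonal. Their total contribution has $L^2$ norm $O(N^{-2}N^{3/2}r^{-1/2})=O(N^{-1/8})$.

For $K^<$ we write $q_i=1-p_i$ and estimate the two parts separately. Given $z_i$ and $z_j$, the terms $\gamma_{ik}$ with $k\neq i,j$ are independent and centred. Hence
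\[
\E_t\ \frac1n\sum_{i\neq j}|\Kt^<_{ij}|\,\Big|\frac1n\sum_{k\neq i,j}\gamma_{ik}\Big|\lesssim Nr\cdot N^{-1/2}=N^{-1/4}.
\]
The part with $p_i$ is a pair term whose kernel has norm $O(r)$, by Minkowski's inequality. Lemma \ref{lem:count}(i) bounds its $L^2$ norm by $O(r)$. \\

\noindent\textbf{Truncation.} We have $|h_1+h_2|\lesssim|Y|^{-1}+|w|$. Let $h$ be the restriction of $h_1+h_2$ to the set $\{|Y|>r,\ |w|\leq\log N\}$. Then $\|h\|\lesssim1$, $\sup_z\|h(z,\cdot)\|\lesssim\log N$ and $\sup|h|\lesssim N^{3/4}$. So \eqref{eq:adm} holds. The discarded kernel has norm $O(r^{1/2})$, and Lemma \ref{lem:count}(i) applies to it. Finally, both parts of that lemma and Cauchy--Schwarz show that $\E_t(|\U[h]|-Q)\lesssim N^{-1}$. We collect all the small terms in $\Err_1$.
\end{proof}

\noindent We now return to finite $B$. Let $\Good$ be the set of configurations with
\begin{equation}\label{eq:good}
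\text{(a) }\max_i|v_i|<\log N,\qquad\text{(b) }\min_{i\neq k}|X_i-X_k|>r_0,\qquad\text{(c) }S<N^{3\eta}.
\end{equation}
Write $\chi_i'$ and $\chi_i''$ for the values of $\chi'$ and $\chi''$ at $|v_i^\perp|^2/2$, and define
\[
P=-\frac1B\sum_i\chi_i'\,Jv_i\cdot\F_i,\qquad\At=A-G-P .
\]

\begin{lem}[The full derivative]\label{lem:full}
Along \eqref{NL}, the following bounds hold whenever the configuration is in $\Good$.
\begin{enumerate}[label=(\roman*)]
\item $|P|\leq1$ and $|\dot X_i|\lesssim\log N$. The time derivatives of $|v_i|$, $S$ and $G$ are $O(N^4)$.
\item $|\dd\At_t/\dd t|\leq Q+C+\Err$, where $\Err\geq0$ and $\E_t[\one_\Good\Err]\lesssim N^{-\eta}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Good$ we have $|x_i-X_i|\leq B^{-1}\log N\leq r_0/4$. So $|x_i-x_k|$ and $|X_i-X_k|$ are comparable, and
\begin{equation}\label{eq:force}
\begin{gathered}
|\F_i|\lesssim S_i^{(2)}\leq N^{1+3\eta},\qquad|\dot\F_i|\lesssim S_i^{(3)}\log N,\\
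\Big|e\cdot\F_i-\frac1n\sum_{k\neq i}K(X_i-X_k)\Big|\lesssim\frac{\log N}B\,S_i^{(3)}.
\end{gathered}
\end{equation}
Recall that $B\geq N^{1+4\eta}$. Thus $|P|\lesssim B^{-1}NS\log N\leq N^{-\eta}\log N$, and \eqref{GC} gives $|\dot X_i|\lesssim\log N$. The magnetic force does not change $|v_i|$, so $|\frac{\dd}{\dd t}|v_i||\leq|\F_i|$. Furthermore $|\dot S|\lesssim r_0^{-3}\log N$. By Lemma \ref{lem:two}(i), $|\dot G|\lesssim N(r_0^{-2}\log N+r_0^{-1}N^{1+3\eta})$. This proves (i).

Since $F_N$ is constant along the flow,
\[
\dot A=-\frac{\dd}{\dd t}\sum_i\ell(t,z_i)+\sum_i\chi_i'\,v_i^\perp\cdot\F_i .
\]
We also have $\frac{\dd}{\dd t}(Jv_i\cdot\F_i)=-Bv_i^\perp\cdot\F_i+Jv_i\cdot\dot\F_i$. The last sum in $\dot A$ therefore cancels against $\dot P$, and
\[
\frac{\dd\At}{\dd t}=-\frac{\dd\Theta}{\dd t}+\frac1B\sum_i\Big(\chi_i'\,Jv_i\cdot\dot\F_i+\chi_i''\,(v_i^\perp\cdot\F_i)(Jv_i\cdot\F_i)\Big).
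\]
By \eqref{GC},
\[
\frac{\dd\Theta}{\dd t}-\D\Theta=\sum_i\Big(\frac{J\F_i}B\cdot\nabla_{X_i}\Theta+\Big[e\cdot\F_i-\frac1n\sum_{k\neq i}K(X_i-X_k)\Big]\partial_{u_i}\Theta\Big).
\]
Lemma \ref{lem:two}(i) gives $|\nabla_{X_i}\Theta|\lesssim S_i^{(2)}$ and $|\partial_{u_i}\Theta|\lesssim\log N+S_i^{(1)}$. Using \eqref{eq:force} and $(S_i^{(2)})^2\leq S_i^{(1)}S_i^{(3)}$, we obtain
\begin{equation}\label{eq:mag}
\Big|\frac{\dd\At}{\dd t}+\D\Theta\Big|\lesssim\Err_2:=\frac{\log^2N}B\sum_iS_i^{(1)}S_i^{(3)} .
\end{equation}
In the product $S_i^{(1)}S_i^{(3)}$ we separate the terms with two different partners from those with the same partner. This gives
\[
\E_t\big[\one_\Good S_i^{(1)}S_i^{(3)}\big]\lesssim\int_{|Y|>r_0}\frac{\dd Y}{|Y|^3}+\frac1N\int_{|Y|>r_0}\frac{\dd Y}{|Y|^4}\lesssim N^\eta .
\]
Hence $\E_t[\one_\Good\Err_2]\lesssim N^{-3\eta}\log^2N$. Lemma \ref{lem:gc} now gives (ii), with $\Err=\Err_1+C\Err_2$.
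\end{proof}

\begin{lem}[Tails in the condensate]\label{lem:tails}
One can fix $\delta$, independently of $N$ and $B$, such that for $0\leq\lambda\leq\log^2N$,
\begin{gather*}
\PP_t(G>\lambda)\lesssim e^{-40\lambda/\eta}+N^{-10},\qquad\PP_t(G<-\lambda)\lesssim e^{-\lambda}+N^{-1/4},\\
\PP_t\Big(S>\tfrac12N^{3\eta},\ \min_{i\neq k}|X_i-X_k|\geq r_0\Big)\lesssim N^{-10}.
\end{gather*}
\end{lem}

\begin{proof}
Split $g=g^>+g^<$ at $|Y|=r$. Since $|g|\leq C_0W$ and $\rho$ is bounded, $g^>$ satisfies \eqref{eq:adm} with $\sigma=C\delta^{1/2}$, where $C$ does not depend on $\delta$. We fix $\delta$ so that $c_0/\sigma\geq40/\eta$. Then Lemma \ref{lem:count} controls both tails of $\U[g^>]$.

Call a pair close if $|Y|\leq r$. The averages of $g^<$ are $O(r^2)$, and so
\[
\U[g^<]=\frac1n\sum_{\text{close pairs}}g_{ik}+O(Nr^2).
\]
Each close pair contributes at most $C_0$. If there are at least $j^2$ close pairs, then they contain a forest with $j$ edges. Such a forest has at most $2j$ vertices. Integrating out its leaves one at a time shows that this event has probability at most $C_j(N^2r^3)^j=C_jN^{-j/4}$. The choice $j=40$ gives the upper tail of $G$. The choice $j=1$ gives the lower tail.

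For the last bound, let $S'$ be the part of $S$ that comes from pairs with $|Y|\geq r_0$. Each term of $(S')^j$ corresponds to a multigraph with $j$ edges. Suppose that a spanning forest of this graph has $l$ edges. We bound each of the other $j-l$ factors by $r_0^{-2}=N^{2+2\eta}$ and integrate out the forest, which gives a constant. There are $O(N^{2l})$ such terms. Hence
\[
\E_t(S')^j\leq C_j\max_{l\leq j}N^{-2j}N^{2l}N^{(2+2\eta)(j-l)}\leq C_jN^{2\eta j}.
\]
Markov's inequality with $j\geq10/\eta$ concludes the proof.
\end{proof}

\noindent To describe the fluctuations, we set
\[
\zeta_N(t,\varphi)=\sqrt N\Big(\frac1N\sum_i\varphi(x_i(t),u_i(t))-\int\varphi f(t)\Big),\qquad\varphi\in C_b^1(\T^3\times\R).
\]
Given $t$ and $\varphi$, let $(\varphi_s)_{0\leq s\leq t}$ solve the adjoint of the linearized equation,
\begin{equation}\label{Adj}\tag{Adj}
D\varphi_s+\Lambda_s\varphi_s=0,\qquad\varphi_t=\varphi,\qquad(\Lambda_s\varphi)(X')=\int K(X-X')\,\partial_u\varphi(z)\,f(s,z)\,\dd z .
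\end{equation}
Since $K\in L^1$, the operator $\Lambda_s$ is bounded on $C_b^1$ after one integration by parts in $u$. So \eqref{Adj} has a unique solution in that space.

\begin{thm}[Mean field limit for the strongly magnetized Coulomb plasma]\label{thm:main}
Let the initial data be as in \eqref{In}, and let $f$ solve \eqref{VP}. For all $T,\varepsilon>0$ there are $c,C>0$ such that the following holds for all $N\geq2$, $B\geq N^{1+\varepsilon}$ and $t\in[0,T]$.
\begin{enumerate}[label=(\roman*)]
\item There is a set $\Omega_N$ of initial configurations, independent of $t$ and invariant under permutations, with $\PP(\Omega_N)\geq1-CN^{-c}$. On its image under the flow at time $t$,
\[
F_N(t)\leq CN^\varepsilon\prod_{i=1}^Nf(t,x_i,u_i)\,m(v_i^\perp).
\]
\item For $1\leq k\leq N$, the $k$ particle marginal satisfies
\[
\big\|F_N^{(k)}(t)-(f(t)\,m)^{\otimes k}\big\|_{L^1}\leq C\Big(N^{-c}+\sqrt{\frac{k\log N}N}\Big).
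\]
\item For $\varphi\in C_b^1$, the difference $\zeta_N(t,\varphi)-\zeta_N(0,\varphi_0)$ tends to zero in probability as $N\to\infty$, uniformly in $B\geq N^{1+\varepsilon}$. In particular, for finitely many times and test functions the variables $\zeta_N(t,\varphi)$ converge jointly in law to centred Gaussians. Their covariances are those of the functions $\varphi_0$ under $f_0$.
\end{enumerate}
\end{thm}

\begin{rmk}\label{rmk:scope}
There is no upper bound on $B$, and no stability or smallness is required of $f_0$. The same proof, with $P=0$, applies to the system with $B=\infty$.

The theorem says nothing about $B=0$ or, more generally, about $B\ll N$. In that range, encounters closer than a cyclotron radius deflect the particles, and Lemma \ref{lem:two} has no analogue. The lemma also uses that $\psi$ does not depend on $v^\perp$. This is why the perpendicular velocities are taken to be independent in \eqref{In}.
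\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to consider large $N$. To the conditions (a), (b), (c) of \eqref{eq:good} we add
\[
\text{(d) }G<M,\qquad\text{(e) }\At<M .
\]
Let $\Omega_N$ be the event that all five conditions hold throughout $[0,T]$. Let $\tau$ be the first time at which one of them fails, with $\tau=T$ on $\Omega_N$. For $t<\tau$ we have $A_t\leq2M+1$. So \eqref{eq:change} gives, for every $\Phi\geq0$,
\begin{equation}\label{eq:dom}
\E[\one_{t<\tau}\Phi_t]\lesssim N^{\eta/2}\,\E_t[\one_\Good\Phi].
\end{equation}
We will also use the following fact. Since $\nabla_x\ell$ is bounded, under condition (a) we have
\begin{equation}\label{eq:xX}
\sum_i|\ell(t,x_i,u_i)-\ell(t,X_i,u_i)|\lesssim\frac{N\log N}B,
\end{equation}
and the right-hand side tends to zero. \\

\noindent\textbf{(1) Initial time.} Under both $\PP$ and $\PP_t$ the velocities have Gaussian tails. So the probability that $\max_i|v_i|>\log N-1$ is $O(N^{-10})$. Outside this event, \eqref{eq:xX} gives $|A_0|\leq1$, and hence $\PP\leq3\PP_0$ there. Let $\Omega^0$ be the event that, at time $0$,
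\[
\max_i|v_i|\leq\log N-1,\quad\min_{i\neq k}|X_i-X_k|\geq2r_0,\quad S\leq N^{3\eta}-1,\quad G\leq M-1 .
\]
The second condition fails with $\PP_0$-probability $O(N^2r_0^3)=O(N^{-1})$. By Lemma \ref{lem:tails}, $\PP(\Omega^0)\geq1-CN^{-1}$. On $\Omega^0$ we have $\At_0\leq2-G_0$, and so
\begin{equation}\label{eq:init}
\PP(\Omega^0,\ \At_0>\lambda)\lesssim e^{-\lambda}+N^{-1/4},\qquad0\leq\lambda\leq M .
\end{equation}

\noindent\textbf{(2) Conditions (a) to (d).} Let $\Phi$ be one of the functions $\max_i|v_i|$, $S$ and $G$, and let $a$ be its threshold in (a), (c) or (d). If $\Omega^0$ holds and $\Phi_\tau\geq a$, then $\Phi$ has crossed the interval $[a-1,a]$ before time $\tau$. By Lemma \ref{lem:full}(i) and \eqref{eq:dom}, this has probability at most
\[
\E\int_0^\tau|\dot\Phi_t|\,\one_{\Phi_t\geq a-1}\,\dd t\lesssim N^{4+\eta/2}\sup_t\PP_t(\Good,\ \Phi\geq a-1)\lesssim N^{-5}.
\]
The last step uses the Gaussian tails and Lemma \ref{lem:tails}.

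If $\Omega^0$ holds and (b) fails at time $\tau$, then some distance has crossed the interval $[r_0,2r_0]$ at a speed $O(\log N)$. In the same way, this has probability at most
\[
C\,N^{\eta/2}\,\frac{\log N}{r_0}\,\sup_t\sum_{i<k}\PP_t\big(|X_i-X_k|\leq2r_0\big)\lesssim N^{\eta/2}N^2r_0^2\log N\lesssim N^{-\eta}.
\]

\noindent\textbf{(3) Condition (e).} Let $c_1=c_0/(4\sigma_1)$ and define
\[
R=\big(c_1Q+2G^+-A\big)^+ .
\]
By \eqref{eq:change} and Cauchy--Schwarz,
\[
\E\big[\one_{t<\tau}e^{R_t}\big]\leq1+\big(\E_te^{2c_1Q}\big)^{1/2}\big(\E_t[\one_{G<M}e^{4G^+}]\big)^{1/2}\lesssim1 .
\]
The first factor is bounded by Lemma \ref{lem:count}(ii), since $Q\leq\log^2N$. The second is bounded by Lemma \ref{lem:tails}, since $e^{4M}=N^\eta$. Jensen's inequality in $t$ now bounds the expectation of $\exp(T^{-1}\int_0^\tau R_t\,\dd t)$. Together with \eqref{eq:dom} and Lemma \ref{lem:full}(ii), this gives
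\begin{equation}\label{eq:R}
\PP\Big(\int_0^\tau R_t\,\dd t>\lambda\Big)\lesssim e^{-\lambda/T},\qquad\PP\Big(\int_0^\tau\Err_t\,\dd t>1\Big)\lesssim N^{-\eta/2}.
\end{equation}

For $t<\tau$, the definition of $R$ gives $c_1Q+2G^+\leq A+R\leq\At+G+1+R$. Hence $c_1Q\leq\At+1+R$. Inserting this into Lemma \ref{lem:full}(ii) yields
\[
\frac{\dd\At_t}{\dd t}\leq c_1^{-1}\big(\At_t+1+R_t\big)+C+\Err_t .
\]
By Gronwall's lemma there is a constant $C_1\geq1$ such that
\[
\At_\tau\leq C_1\Big(1+\At_0^++\int_0^\tau(R_t+\Err_t)\,\dd t\Big).
\]
Choose $\lambda=M/(4C_1)$ in \eqref{eq:init} and \eqref{eq:R}. Outside an event of probability $O(N^{-c})$, we get $\At_\tau\leq2C_1+M/2<M$. Together with steps (1) and (2), this proves $\PP(\Omega_N)\geq1-CN^{-c}$. \\

\noindent\textbf{(4) Propagation of chaos.} On $\Omega_N$ we have $A_t\leq2M+1$ for all $t\in[0,T]$. With \eqref{eq:xX} this gives (i).

Let $\widetilde F$ be the density at time $t$ conditioned on $\Omega_N$. It is symmetric, and $\|\widetilde F-F_N(t)\|_{L^1}\lesssim N^{-c}$. By (i), its relative entropy with respect to $(f(t)m)^{\otimes N}$ is $O(\log N)$. Relative entropy with respect to a product measure is superadditive over disjoint groups of particles. So the $k$ particle marginal of $\widetilde F$ has relative entropy at most $C\log N/\lfloor N/k\rfloor$. Pinsker's inequality gives (ii). \\

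\noindent\textbf{(5) Fluctuations.} On $\Omega_N$, replacing $x_i$ by $X_i$ changes $\zeta_N$ by $O(\sqrt N\log N/B)$. Let
\[
h_\varphi=K(Y)\big(\partial_u\varphi_s(z)-\partial_u\varphi_s(z')\big).
\]
Splitting $\Kt\,\partial_u\varphi_s(z)$ with $1=q+p$, we find
\[
\frac1n\sum_{i\neq k}\Kt_{ik}\,\partial_u\varphi_s(z_i)=\U[h_\varphi]+\sum_k\Big(\Lambda_s\varphi_s(X_k)-\int\rho\,\Lambda_s\varphi_s\Big).
\]
By \eqref{Adj}, the last sum cancels the mean field transport of $\sum_i\varphi_s(z_i)-N\int\varphi_sf(s)$. Using \eqref{GC} and \eqref{eq:force}, we obtain on $\Good$
\[
\Big|\frac{\dd}{\dd s}\Big(\sum_i\varphi_s(z_i)-N\int\varphi_sf(s)\Big)\Big|\leq|\U[h_\varphi]|+C\Err_2,
\]
with $\Err_2$ as in \eqref{eq:mag}. Split $h_\varphi$ at $|Y|=r$ and apply the two bounds of Lemma \ref{lem:count}(i). This gives $\E_s|\U[h_\varphi]|\lesssim r^{-1/2}+Nr\lesssim N^{3/8}$. By \eqref{eq:dom},
\[
\E\big[\one_{\Omega_N}|\zeta_N(t,\varphi)-\zeta_N(0,\varphi_0)|\big]\lesssim N^{\eta/2-1/8}\longrightarrow0 .
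\]
The Gaussian limit follows from the central limit theorem for the independent initial data.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BFM} B.~R. Beck, J.~Fajans and J.~H. Malmberg. Measurement of collisional anisotropic temperature relaxation in a strongly magnetized pure electron plasma. \emph{Phys. Rev. Lett.} 68 (1992), 317--320.

\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977), 101--113.

\bibitem{BDJ} D.~Bresch, M.~Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{BJW} D.~Bresch, P.-E. Jabin and Z.~Wang. Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.} 172 (2023).

\bibitem{Dob} R.~L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13 (1979), 115--123.

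\bibitem{DJ} M.~Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{EF} O.~C. Eldridge and M.~Feix. Numerical experiments with a plasma model. \emph{Phys. Fluids} 6 (1963).

\bibitem{FHP} M.~Feistl-Held and P.~Pickl. On the mean-field limit for the Vlasov--Poisson system. Preprint, 2025.

\bibitem{FW} X.~Feng and Z.~Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem{FS} E.~Fr\'enod and E.~Sonnendr\"ucker. Homogenization of the Vlasov equation and of the Vlasov--Poisson system with a strong external magnetic field. \emph{Asymptot. Anal.} 18 (1998), 193--213.

\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a and J.~Zinn. Exponential and moment inequalities for U-statistics. In \emph{High Dimensional Probability II}, Birkh\"auser, 2000.

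\bibitem{GSR} F.~Golse and L.~Saint-Raymond. The Vlasov--Poisson system with strong magnetic field. \emph{J. Math. Pures Appl.} 78 (1999), 791--817.

\bibitem{HKI} D.~Han-Kwan and M.~Iacobelli. From Newton's second law to Euler's equations of perfect fluids. \emph{Proc. Amer. Math. Soc.} 149 (2021), 3045--3061.

\bibitem{HJ} M.~Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 891--940.

\bibitem{JW} P.-E. Jabin and Z.~Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271 (2016), 3588--3627.

\bibitem{LP} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225 (2017), 1201--1231.

\bibitem{NN} P.~T. Nam and T.~T. Nguyen. Propagation of chaos with singular potentials: A weighted duality approach. arXiv:2611.25687.

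\bibitem{NP} R.~A. Neiss and P.~Pickl. A mean field limit for the Hamiltonian Vlasov system. arXiv preprint, November 2018.

\bibitem{ON} T.~M. O'Neil. Collision operator for a strongly magnetized pure electron plasma. \emph{Phys. Fluids} 26 (1983).

\bibitem{P1} P.~Pickl. A simple derivation of mean field limits for quantum systems. \emph{Lett. Math. Phys.} 97 (2011), 151--164.

\bibitem{P2} P.~Pickl. Derivation of the time dependent Gross--Pitaevskii equation with external fields. \emph{Rev. Math. Phys.} 27 (2015), 1550003.

\bibitem{Ser} S.~Serfaty, with an appendix by M.~Duerinckx and S.~Serfaty. Mean field limit for Coulomb-type flows. \emph{Duke Math. J.} 169 (2020), 2887--2935.

\end{thebibliography}

\end{document}
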